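\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcounter{tbox}
\newcommand{\sta}[1]{\par\medskip\refstepcounter{tbox}\noindent(\thetbox)\ {\itshape #1}\par\medskip}

\title[The complexity of 4-coloring $H$-free graphs]{The complexity of 4-coloring $H$-free graphs for every $H$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A graph is \emph{$H$-free} if none of its induced subgraphs is isomorphic to $H$. Write $P_t$ for the $t$-vertex path, $+$ for disjoint union, and $rH$ for $r$ disjoint copies of $H$. We determine the complexity of the \textsc{$4$-Coloring Problem} on $H$-free graphs for every graph $H$. It is solvable in polynomial time if $H$ is an induced subgraph of $rP_4$, $P_5+P_3+rP_1$ or $P_6+rP_2$ for some $r$, and it is \textsf{NP}-complete otherwise. The same classification holds for precoloring extension. We also classify the \textsc{List-$4$-Coloring Problem}, where the only change is that $P_5+rP_2$ replaces $P_6+rP_2$. Along the way we obtain a short independent proof of the theorem of Chudnovsky, Spirkl and Zhong on $4$-coloring $P_6$-free graphs.
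\end{abstract}

\maketitle

\section{Introduction}

Our graphs are finite and have no loops or parallel edges, and $[k]=\{1,\ldots,k\}$. Let $G$ be a graph and $X\subseteq V(G)$. We write $G|X$ for the subgraph induced on $X$, and often identify it with $X$. The \emph{anticomponents} of $X$ are the components of its complement graph, and $X$ is \emph{anticonnected} if there is only one. The vertices outside $X$ with a neighbor in $X$ form $N(X)$, and $N[X]=X\cup N(X)$. Two disjoint sets are \emph{complete} to each other if all edges between them are present, and \emph{anticomplete} if none is. A vertex outside $X$ that is neither complete nor anticomplete to $X$ is \emph{mixed} on $X$, and $X$ is a \emph{module} if there is no such vertex. A \emph{linear forest} is a disjoint union of paths.

An instance of the \textsc{List-$k$-Coloring Problem} is a graph $G$ with a list $L(v)\subseteq[k]$ for each vertex $v$. The question is whether $G$ has an \emph{$L$-coloring}, that is, a proper coloring in which each vertex receives a color from its list. Requiring every list to have size $1$ or $k$ gives the \textsc{$k$-Precoloring Extension Problem}, and requiring size $k$ gives the \textsc{$k$-Coloring Problem}. We put $L^{(i)}=\{v:i\in L(v)\}$.

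A long-standing program, surveyed in \cite{survey}, is to classify these problems on $H$-free graphs. Only linear forests need to be considered.

\begin{theorem}[Holyer \cite{Holyer}; Leven and Galil \cite{LG}; Kami\'nski and Lozin \cite{KL}]\label{forest}
If $k\geq3$ and $H$ is not a linear forest, then the \textsc{$k$-Coloring Problem} is \textsf{NP}-complete on $H$-free graphs.
\end{theorem}

The next two theorems collect the earlier results closest to ours.

\begin{theorem}\label{knownpoly}
For all fixed $k$ and $r$, there are polynomial-time algorithms for:
\begin{itemize}
\item the \textsc{List-$k$-Coloring Problem} with lists of size at most two \textup{(Edwards \cite{Edwards})};
\item the \textsc{List-$k$-Coloring Problem} on $P_5$-free graphs \textup{(Ho\`ang, Kami\'nski, Lozin, Sawada and Shu \cite{HKLSS})} and on $(P_5+rP_1)$-free graphs \textup{(Couturier, Golovach, Kratsch and Paulusma \cite{CGKP})};
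\item the \textsc{List-$k$-Coloring Problem} on $rP_3$-free graphs \textup{(Hajebi, Li and Spirkl \cite{HLS} for $k\leq5$; Chudnovsky, Hajebi and Spirkl \cite{CHS} for all $k$)};
\item the \textsc{List-$3$-Coloring Problem} on $(P_6+rP_3)$-free graphs \textup{(Chudnovsky, Huang, Spirkl and Zhong \cite{CHSZ})};
\item the \textsc{$4$-Precoloring Extension Problem} on $P_6$-free graphs \textup{(Chudnovsky, Spirkl and Zhong \cite{CSZ})}.
\end{itemize}
\end{theorem}

\begin{theorem}\label{knownhard}
The following are \textsf{NP}-complete:
\begin{itemize}
\item the \textsc{$4$-Coloring Problem} on $P_7$-free graphs \textup{(Huang \cite{Huang})};
\item the \textsc{List-$4$-Coloring Problem} on $P_6$-free graphs \textup{(Golovach, Paulusma and Song \cite{GPS})}.
\end{itemize}
\end{theorem}

Hajebi, Li and Spirkl \cite{HLS} gave the first classification covering every $H$, for the \textsc{List-$5$-Coloring Problem}. It was extended to all $k\geq5$ in \cite{CHS}, and a hardness result of Rz\k{a}\.zewski \cite{Rz} carries it over to the \textsc{$k$-Coloring Problem} for $k\geq6$. For four colors, the results above settle all connected $H$ but leave infinitely many disconnected $H$ undecided. We decide all of them.

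\begin{theorem}\label{main}
Let $H$ be a graph. On $H$-free graphs, the \textsc{$4$-Coloring Problem} and the \textsc{$4$-Precoloring Extension Problem} are solvable in polynomial time if $H$ is an induced subgraph of
\[rP_4,\qquad P_5+P_3+rP_1\qquad\text{or}\qquad P_6+rP_2\]
for some $r\geq1$. For every other $H$, both are \textsf{NP}-complete.
\end{theorem}

\begin{theorem}\label{mainlist}
Let $H$ be a graph. On $H$-free graphs, the \textsc{List-$4$-Coloring Problem} is solvable in polynomial time if $H$ is an induced subgraph of $rP_4$, $P_5+P_3+rP_1$ or $P_5+rP_2$ for some $r\geq1$. For every other $H$, it is \textsf{NP}-complete.
\end{theorem}

Both follow from the next four results, in which $r\geq1$ is fixed.

\begin{theorem}\label{p5}
The \textsc{List-$4$-Coloring Problem} is solvable in polynomial time on $(P_5+P_3+rP_1)$-free graphs and on $(P_5+rP_2)$-free graphs.
\end{theorem}

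\begin{theorem}\label{p6}
The \textsc{$4$-Precoloring Extension Problem} is solvable in polynomial time on $(P_6+rP_2)$-free graphs.
\end{theorem}

\begin{theorem}\label{p4}
The \textsc{List-$4$-Coloring Problem} is solvable in polynomial time on $rP_4$-free graphs.
\end{theorem}

\begin{theorem}\label{hard}
The \textsc{$4$-Coloring Problem} is \textsf{NP}-complete on $(P_5+P_4)$-free graphs. It is also \textsf{NP}-complete on graphs that are both $(P_5+P_3+P_2)$-free and $(P_6+P_3)$-free.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{mainlist} from Theorems \ref{p5}--\ref{hard}]
Theorems \ref{p5}--\ref{p4} supply the algorithms. Suppose that $H$ is not among the tractable cases listed for the problem at hand. By Theorem \ref{forest}, we may write $H=P_t+H'$, where $H'$ is a linear forest and $t\geq5$. If $t=5$, then $H'$ is not an induced subgraph of any $rP_2$ or $P_3+rP_1$. So it contains an induced $P_4$ or $P_3+P_2$, and Theorem \ref{hard} applies. If $t\geq7$, or if $t=6$ and the problem has arbitrary lists, then Theorem \ref{knownhard} applies. In the remaining case $t=6$ and $H'$ contains an induced $P_3$, so Theorem \ref{hard} applies again.
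\end{proof}

As in \cite{HLS}, each algorithm first replaces the input by polynomially many instances with smaller lists. Section \ref{sec:profile} gives one theorem that performs this step in all cases. Sections \ref{sec:p5}, \ref{sec:p6} and \ref{sec:p4} then prove Theorems \ref{p5}, \ref{p6} and \ref{p4}, and Section \ref{sec:hard} proves Theorem \ref{hard}. The last bullet of Theorem \ref{knownpoly} is never used, so Sections \ref{sec:profile} and \ref{sec:p6} contain a new proof of it. The exponents of our running times are very large, and we make no attempt to reduce them.

\section{Profiles and homogeneous sequences}\label{sec:profile}

From now on all lists are subsets of $[4]$. If $H$ is the excluded linear forest, we put $\ell=2|V(H)|$, so that the input graph is $P_\ell$-free. Inputs with a clique of size five are rejected at once. A quantity is \emph{bounded} if it has an upper bound independent of the input.

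A vertex is \emph{big} if its list has at least three colors. For $T\subseteq[4]$, put $\overline T=[4]\setminus T$. Two lists of size at least two are disjoint only if they are complementary sets of size two. A list assignment is \emph{reduced} if its lists are nonempty and no vertex with list $\{i\}$ has a neighbor in $L^{(i)}$. By repeatedly deleting such colors, we either make an assignment reduced without changing its colorings, or find that it has none.

Fix $s$. A \emph{tuple} is a sequence of at most $s$ distinct vertices. Two tuples \emph{clash} under $L$ if they share a vertex whose list has size at least two, or if a vertex of one is adjacent to a vertex of the other and their lists intersect. Consider a sequence $F^1,\ldots,F^m$ of tuples of equal length, with repetitions allowed, and let $v^i$ be the entry of $F^i$ in position $v$. The sequence is \emph{$L$-homogeneous} if
\begin{itemize}
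\item no two of its terms clash;
\item $L(v^i)$ depends only on $v$; and
\item whether $u^i$ is adjacent to $v^j$ depends only on $u$, $v$ and the sign of $j-i$.
\end{itemize}
Positions $u,v$ are \emph{linked} if $u^i$ is adjacent to $v^j$ for some $i\neq j$. Linked positions have disjoint lists. If two or more pairwise unlinked positions induce a connected graph, then the $m$ copies of this graph are pairwise disjoint and anticomplete, since a vertex lying in two copies would have a neighbor in both.

The next theorem produces what \cite{HLS} calls a spanning profile. Families of quasi-polynomial size with a similar purpose appear in \cite{GLMN,NR}; they come from branching on vertices with many neighbors, in the style of \cite{GL}. To reach polynomial size we combine the minimax theorem with $\varepsilon$-nets. That combination is borrowed from work on separating cliques from stable sets \cite{BLT} and on sample compression \cite{MY}; see also \cite{CS}.

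\begin{theorem}\label{profile}
Fix $\ell,s,m$. Let $G$ be a $P_\ell$-free graph with a list assignment $L_0$. Suppose that for every assignment $L$ of nonempty lists, certain tuples are called \emph{$L$-bad}, in such a way that
\begin{itemize}
\item $L$-bad tuples can be recognized in polynomial time;
\item if $L'(v)\subseteq L(v)$ for all $v$, then every $L'$-bad tuple is $L$-bad; and
\item there is no $L$-homogeneous sequence of $m$ $L$-bad tuples.
\end{itemize}
Then one can compute in polynomial time a set $\mathcal L$ of reduced list assignments contained in $L_0$, none of which has a bad tuple, such that every $L_0$-coloring is an $L$-coloring for some $L\in\mathcal L$.
\end{theorem}

\begin{proof}
Let $\phi$ be an $L_0$-coloring. For $S\subseteq V(G)$, partition $V(G)$ into \emph{$S$-cells}: each vertex of $S$ is a cell, and the other vertices are grouped by their neighbors in $S$. Let $\phi_S(v)$ be the set of colors that $\phi$ uses on the cell of $v$. It contains $\phi(v)$, and it can only shrink when $S$ grows.

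We will find $S$ of bounded size such that the assignment $v\mapsto L_0(v)\cap\phi_S(v)$ has no bad tuple. This suffices. Indeed, the algorithm tries every $S$ up to that size and every way of giving a color set to each cell, intersects with $L_0$, reduces the result if possible, and keeps it if it has no bad tuple.

\sta{\label{cells}There is a bounded $d$ such that every $S$ has at most $(|S|+2)^d$ cells.}

By the Sauer--Shelah lemma \cite{Sauer}, it is enough to bound the size of a set shattered by the neighborhoods of $G$. Since $G$ is $4$-colorable, a large shattered set contains a large stable set $I$. For each pair in $I$, choose a vertex whose neighbors in $I$ are exactly that pair. Ramsey's theorem gives $\ell$ vertices of $I$ for which all the chosen vertices have the same color under $\phi$. This yields an induced $P_{2\ell-1}$, which is impossible. So \eqref{cells} holds.

\medskip
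We use the $\varepsilon$-net theorem \cite{HW} in the following form. Suppose that a family of subsets of a finite set has at most $(Cn)^C$ traces on each set of $n\geq1$ elements. Then for every probability distribution and every $\delta>0$, some set of size bounded in terms of $C$ and $\delta$ meets all members of probability at least $\delta$.

Let $L$ be any assignment for which $\phi$ is an $L$-coloring. Say that $S$ \emph{hits} a vertex $v$ if $L(v)\not\subseteq\phi_S(v)$, and that it hits a tuple if it hits one of its entries.

\sta{\label{weak}There are constants $b$ and $\delta>0$ such that, for every probability distribution on the $L$-bad tuples, some set of at most $b$ vertices hits a random tuple with probability at least $\delta$.}

By Ramsey's theorem and the third hypothesis, there is a bounded $R$ such that every sequence of $R$ bad tuples has two clashing terms. Hence two independent samples $F,F'$ clash with probability at least $R^{-2}$. Put $\varepsilon=(5s^2R^2)^{-1}$. We can fix two positions, with entries $u$ in $F$ and $v$ in $F'$, so that one of the following has probability at least $\varepsilon$:
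\begin{itemize}
\item $u=v$ and $|L(u)|\geq2$;
\item for a fixed color $i$, the vertices $u,v$ are adjacent and lie in $L^{(i)}$.
\end{itemize}
In the first case, some $x$ with $|L(x)|\geq2$ equals $u$ with probability at least $\varepsilon$, and we take $\{x\}$.

In the second case, put $\mu(A)=\Pr[v\in A\cap L^{(i)}]$. If some $q$ with $\phi(q)=i$ has $\mu(N(q))\geq\varepsilon/4$, take $\{q\}$, which hits all of $N(q)\cap L^{(i)}$. Suppose there is no such $q$. By \eqref{cells} and the $\varepsilon$-net theorem, some $S$ of bounded size meets every set $N(x)\setminus N(y)$ of $\mu$-measure at least $\varepsilon/4$. Then the cell of a vertex $x$ with $\mu(N(x))\geq\varepsilon/2$ contains no vertex of color $i$. With probability at least $\varepsilon/2$, the vertex $u$ is such a vertex and lies in $L^{(i)}$, and then $S$ hits $u$. So \eqref{weak} holds.

\sta{\label{strong}Some set of bounded size hits every $L$-bad tuple.}

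Call a set of at most $b$ vertices a \emph{test}. By \eqref{weak} and the minimax theorem, there is a distribution on tests under which each bad tuple is hit with probability at least $\delta$. Which of $n$ given tests hit a tuple is determined by the lists of its entries and by their cells with respect to the union of these tests. By \eqref{cells}, there are polynomially many possibilities in $n$. The $\varepsilon$-net theorem, with the tests as ground set, therefore gives boundedly many tests that together hit all bad tuples. Their union satisfies \eqref{strong}.

\medskip
For $j=0,\ldots,4s-1$, apply \eqref{strong} to $L_j$ to obtain $S_j$, and put $L_{j+1}(v)=L_j(v)\cap\phi_{S_j}(v)$. An $L_{4s}$-bad tuple would be bad in every round, so the total size of its lists would drop $4s$ times. This is impossible because the lists stay nonempty. Thus $S=\bigcup_jS_j$ is as required.
\end{proof}

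\section{Five-vertex paths and hubs}\label{sec:p5}

In this section we prove Theorem \ref{p5}. We start with the constraint problem in which the reduction ends.

A \emph{system} consists of variables and constraints. Each variable $D$ has an explicitly given domain $\Omega_D$, partitioned into two-element sets called \emph{pairs}. Each constraint has two \emph{ends}, located at variables that may coincide, and it specifies which values at one end are \emph{partners} of which values at the other. A \emph{solution} assigns values to the variables so that every constraint receives partners. An end at $D$ is \emph{plain} if there is a pair $P\subseteq\Omega_D$ such that every partner of a value in $\Omega_D\setminus P$ is a partner of all values in $\Omega_D$. We fix one such pair for each plain end.

\begin{lemma}\label{system}
If every variable of a system carries at most one end that is not plain, then the existence of a solution can be decided in polynomial time.
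\end{lemma}

\begin{proof}
Call $S\subseteq\Omega_D$ \emph{basic} if it is a singleton, a pair or $\Omega_D$. We build a $2$-CNF formula with a variable $x_{D,S}$ for each basic set. It has the clauses $x_{D,\Omega_D}$, the clauses $x_{D,S}\to x_{D,S'}$ for $S\subseteq S'$, and the clauses $\neg x_{D,S}\vee\neg x_{D,S'}$ for disjoint $S,S'$. For a value $\alpha$ at a plain end at $D$ with pair $P$, write $n(\alpha)$ for $x_{D,P\setminus\{\alpha\}}$. A constraint with ends at $D,D'$ contributes as follows.
\begin{itemize}
\item If both ends are plain, add $n(\alpha)\vee n(\beta)$ whenever $\alpha,\beta$ are not partners.
\item If only the end at $D'$ is plain, add $x_{D,S}\to n(\beta)$ whenever $\beta$ has no partner in $S$. Also draw an arc from $D$ to $D'$.
\item If neither is plain, add $\neg x_{D,S}\vee\neg x_{D',S'}$ whenever no value in $S$ has a partner in $S'$.
\end{itemize}
At most one arc leaves each variable, so the directed cycles, including loops, are disjoint. For each such cycle $D_1\to\cdots\to D_h\to D_1$, let $P_i$ be the pair of the plain end of the cycle's arc entering $D_i$. Test by dynamic programming whether the constraints of the cycle have a solution with the value of $D_1$ in $P_1$. If they do not, add the clause $\neg x_{D_1,P_1}$.

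Given a solution $(\alpha_D)$, make $x_{D,S}$ true when $\alpha_D\in S$. If $n(\alpha)$ is false, then $\alpha_D=\alpha$ or $\alpha_D\notin P$, so every partner of $\alpha_D$ is a partner of $\alpha$. It follows that all clauses hold.

Conversely, take a satisfying assignment, and let $S_D$ be the smallest basic set with $x_{D,S_D}$ true. Then $n(\alpha)$ is false for all $\alpha\in S_D$. We choose each value from $S_D$, which satisfies all constraints with two plain ends. Constraints with no plain end use pairwise distinct variables, and the third bullet lets us satisfy them. For an arc $D\to D'$, each value in $S_{D'}$ has a partner in $S_D$. So it is enough to satisfy the directed cycles: any other variable with no outgoing arc can then be set arbitrarily, and the rest are set by following arcs backwards.

Consider a cycle as above. Starting from any $\beta\in S_{D_i}$ and choosing partners backwards around the cycle, we return to $D_i$ with some $\alpha\in S_{D_i}$. If $S_{D_i}\neq P_i$, then either $S_{D_i}$ is a singleton or we can take $\beta\notin P_i$. In both cases, giving $D_i$ the value $\alpha$ satisfies the cycle. So assume $S_{D_i}=P_i$ for all $i$. If some $\beta\in P_i$ is a partner of both values in $P_{i+1}$, we can start at $\beta$ and return to it. Otherwise, plainness shows that no value in $P_i$ has a partner outside $P_{i+1}$. Since $x_{D_1,P_1}$ is true, the cycle has a solution starting in $P_1$, and this solution stays in the sets $P_i$.
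\end{proof}

\begin{lemma}\label{split}
The \textsc{List-$4$-Coloring Problem} is solvable in polynomial time on instances $(G,L)$ given with a partition $(X,Y,Z)$ of $V(G)$ such that all lists on $X$ are $\{1,2\}$, all lists on $Y$ are $\{3,4\}$, the graphs $G-X$ and $G-Y$ are $P_5$-free, and $G|Z$ is $P_3$-free.
\end{lemma}

\begin{proof}
Edges between $X$ and $Y$ play no role, and we delete them whenever they appear. We call the components of $Z$ simply \emph{cliques}; each has at most four vertices. The components of $X$ and of $Y$ are \emph{atoms}. As long as possible, apply the first applicable rule below, or its analogue for $Y$.
\begin{itemize}
\item[(R1)] Reduce the lists and delete the vertices with one-element lists. Reject if a list becomes empty or an atom is not bipartite.
\item[(R2)] If $z\in Z$ has neighbors on both sides of an atom of $X$, remove $1,2$ from $L(z)$. If its list is now $\{3,4\}$, move $z$ to $Y$; otherwise apply (R1).
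\item[(R3)] If an atom of $X$ has more than two vertices, identify each of its sides to one vertex.
\item[(R4)] Delete an atom $A\subseteq X$ if there is a homomorphism $f$ from $A$ to $X\setminus A$ with $N(x)\cap Z\subseteq N(f(x))$ for all $x\in A$.
\end{itemize}
Each rule preserves the answer and decreases $|V(G)|+|Z|$. Only for (R3) is it unclear that the hypotheses persist. Let $u,v\in Z$ be nonadjacent, both with neighbors in the atom. A shortest path between them through the atom has at most two interior vertices. As (R2) does not apply, it has one if $u,v$ attach to the same side, and two otherwise. Hence an induced $P_5$ in the new $G-Y$ would lift to one in the old $G-Y$: use these paths for interior occurrences of the atom, and arbitrary suitable neighbors at the ends.

Now atoms have at most two vertices, and no vertex of $Z$ has two neighbors in one atom. An atom \emph{touches} a clique if there is an edge between them, and it is \emph{shared} if it touches at least two cliques. A \emph{hub} is a component of $G-X$ or $G-Y$ containing at least three cliques. The next four statements concern a single hub, say in $G-Y$.

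\sta{\label{private}Let $A,B$ be distinct atoms, and let $z$ be a vertex of a clique $Q$ that is adjacent to $x\in A$ and anticomplete to $B$. Suppose that two cliques other than $Q$ touch both atoms. Then $B=\{y\}$, where $N(y)\setminus Q\subseteq N(x)$, and some $z'\in Q$ is adjacent to $y$ and not to $x$.}

Call the two cliques $Q_1,Q_2$, and let $y\in B$ have a neighbor in $Q_1$. A shortest path from $z$ to $y$ through $A\cup Q_1$ must be $z-x-u-y$ with $u\in Q_1$. It cannot be extended to an induced $P_5$. So $B=\{y\}$, and $x$ is adjacent to every neighbor of $y$ outside $Q\cup Q_1$. The same holds with $Q_2$ in place of $Q_1$. Finally, $z'$ exists because (R4) does not apply. So \eqref{private} holds.

\sta{\label{touch}Every shared atom touches every clique of the hub.}

Let $A$ be an atom touching as many cliques as possible, and suppose that it misses one. By connectivity, some atom $B$ touches a clique $Q'$ touched by $A$ and a clique $Q$ missed by $A$. By maximality, $A$ touches a clique $Q''$ missed by $B$. Then $Q''\cup A\cup Q'\cup B\cup Q$ contains an induced $P_5$. So $A$ touches every clique, and a shared atom missing a clique would contradict \eqref{private}. So \eqref{touch} holds.

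\medskip
Let $W$ be the union of the shared atoms. Call a clique $Q$ \emph{plain} if there is a set $T$, consisting of one vertex from each shared atom, such that $N(z)\cap W\in\{T,\emptyset\}$ for all $z\in Q$.

\sta{\label{oneclique}At most one clique of the hub is not plain.}

No vertex of $X$ is mixed on two cliques, since that gives an induced $P_5$. Let $Q$ be a clique that is not plain. Say that it is of the \emph{first kind} if one of its vertices has a neighbor in one shared atom and none in another; then \eqref{private} applies. Otherwise, some shared atom has two vertices with neighbors in $Q$. In both cases there is a shared atom $A_Q$ all of whose vertices are mixed on $Q$.

Suppose that $Q'\neq Q$ is not plain either. By \eqref{touch}, some $t\in A_{Q'}$ has a neighbor in $Q$, and so $t$ is complete to $Q$. Suppose first that $Q$ is of the first kind, with $x,y,z,z'$ as in \eqref{private}. Both $x$ and $y$ are mixed on $Q$ and have neighbors in $Q'$, so both are complete to $Q'$. Each has a common neighbor with $t$, and so is nonadjacent to $t$. If $w\in Q'$ is nonadjacent to $t$, then $x-w-y-z'-t$ is an induced $P_5$.

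So neither clique is of the first kind. Write $A_{Q'}=\{t,t'\}$ and $A_Q=\{x,x'\}$, with $x$ complete to $Q'$. Take neighbors $v\in Q$ of $x'$ and $w\in Q'$ of $t'$. Then $v-x'-x-w-t'$ is an induced $P_5$. So \eqref{oneclique} holds.

\sta{\label{fewatoms}The hub has boundedly many shared atoms.}

Say that an atom \emph{separates} two plain cliques if they attach to different vertices of it. If two atoms each separate some two plain cliques, then some two plain cliques are separated by both. This gives an induced six-cycle, and hence an induced $P_5$. So, with at most one exception, each shared atom has a vertex adjacent to all the vertices of plain cliques that have neighbors in $W$. By (R4), such an atom is determined by its size and its edges to the clique that is not plain, if there is one. So \eqref{fewatoms} holds.

\medskip
Delete the shared atoms of all hubs, and call the remaining components \emph{strands}. Each clique lies in one component of $G-X$ and one of $G-Y$, and a component that is not a hub contains at most two cliques. Thus the cliques of a strand are arranged in a path or a cycle, and each of its atoms touches at most two cliques, which are consecutive. A strand has at most two incidences between a clique and a hub containing it; call these its \emph{ends}. Given a coloring of the shared atoms at each end, dynamic programming over the colorings of the cliques decides whether the strand can be colored compatibly.

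Strands without ends are tested directly. The others are the constraints of a system whose variables are the hubs; a strand with one end receives a second end at a new variable with two interchangeable values. The domain of a hub is the set of $L$-colorings of its shared atoms, which has bounded size by \eqref{fewatoms}. Two colorings form a pair if they differ by exchanging the two colors.

An end at a plain clique is plain. Indeed, exactly one pair of colorings makes the set $T$ monochromatic. Every other coloring denies both colors to all vertices of the clique that have neighbors in $W$. By \eqref{oneclique}, Lemma \ref{system} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{p5}]
Let $H$ be $H_1=P_5+P_3+rP_1$ or $H_2=P_5+rP_2$. Let $F$ be a set of vertices whose lists have size at least two. A \emph{linkage} on $F$ is a symmetric relation, ``linked'', with the following properties.
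\begin{itemize}
\item[(L1)] Linked vertices have disjoint lists.
\item[(L2)] Every induced $P_5$ in $F$ contains two linked vertices.
\item[(L3)] Let $a$ be linked to $b$, and let $c\in F$ be adjacent to $a$ and linked to neither. Let $U$ be the set of vertices of $F$ linked to none of $a,b,c$. If $H=H_1$, then $U$ contains no linked pair and no induced $P_3$. If $H=H_2$, then every two adjacent vertices of $U$ are linked.
\end{itemize}
Put $s=25\ell$, and call a tuple \emph{bad} if its lists have size at least two and it has no linkage. The first two hypotheses of Theorem \ref{profile} are clear.

For the third, take a homogeneous sequence of $r+6$ tuples whose lists have size at least two. Its terms are disjoint. We check that its linked positions form a linkage. Property (L1) was noted in Section \ref{sec:profile}, and (L2) holds since $(r+2)P_5$ contains $H$. In (L3), we can number the first three terms $i,j,k$ so that $c^i-a^i-b^k-a^j-c^j$ is an induced $P_5$. It is anticomplete to all later copies of $U$. An unlinked edge of $U$ then gives $H_2$. A linked pair or an induced $P_3$ in $U$ gives an induced $P_3$ within the next three copies of $U$, and the last $r$ copies of $c$ complete an induced $H_1$.

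By Theorem \ref{profile}, we may therefore assume that $L$ is reduced and has no bad tuple. Delete the vertices with one-element lists. Then repeatedly delete any big vertex that has a color appearing in no list of a neighbor. Treating components separately and using Theorem \ref{knownpoly}, we may assume that $G$ is connected and contains an induced $P_5$ and a big vertex $c_0$.

We claim that for some two-element set $T$, the sets $X=\{v:L(v)=T\}$ and $Y=\{v:L(v)=\overline T\}$ satisfy Lemma \ref{split}, up to renaming colors. Otherwise, for each of the three choices of $\{T,\overline T\}$ there is a \emph{witness}: an induced $P_5$ that misses $X$ or misses $Y$, or an induced $P_3$ that misses both. Take the three witnesses, an induced $P_5$, the vertex $c_0$, and a neighbor of $c_0$ in $L^{(i)}$ for each $i\in L(c_0)$. Adding shortest paths gives a connected set $F$ of at most $25\ell$ vertices. Fix a linkage on $F$.

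Some pair is linked by (L2), while $c_0$ has no links. So there are adjacent $a,c\in F$ such that $c$ has no links and $a$ is linked to some $b$. Define $X,Y$ using $T=L(a)$, and put $Z=F\setminus(X\cup Y)$. Then $Z$ is contained in the set $U$ of (L3), and each link either joins $X$ to $Y$ or lies within $Z$.

There is no link within $Z$. For $H_1$ this is (L3). For $H_2$, property (L3) shows that all neighbors of $c_0$ in $F$ lie in $X\cup Y$. Since $L(c_0)$ meets both $T$ and $\overline T$, they include some $x\in X$ and some $y\in Y$. Suppose that the set $A$ of linked vertices of $Z$ is nonempty. Then some $a'\in A$, linked to $b'$ say, has a neighbor $c'\in F\setminus A$. This $c'$ is linked to neither $a'$ nor $b'$, and to at most one of $x,y$. So one of the edges $c_0x,c_0y$ violates (L3) for $a',b',c'$.

Now every induced $P_5$ in $F$ meets both $X$ and $Y$ by (L2), and $Z$ is $P_3$-free by (L3). This contradicts the presence of the witness for $T$ in $F$. Hence Lemma \ref{split} applies.
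\end{proof}

\section{Six-vertex paths and pieces}\label{sec:p6}

We turn to Theorem \ref{p6}. The list version is hard here, and our algorithm uses the absence of lists in one way: at the end it gives some vertices a color that Theorem \ref{profile} had removed. The last step is a reduction to \textsc{2SAT}, as it is in \cite{CSZ}. We first need a lemma that produces modules.

\begin{lemma}\label{plateau}
Let $G$ be a $P_\ell$-free graph with no clique of size five. Let $Z_0\subseteq Z_1\subseteq\cdots$ be vertex sets such that each vertex mixed on an edge of $Z_t$ lies in $Z_{t+1}$. For $v\in Z_0$, let $K_t$ be the component of $Z_t$ containing $v$. Then for every $\Delta\geq1$ there is $t\leq4\ell\Delta$ with $K_t=K_{t+\Delta}$. Any such $K_t$ is a module.
\end{lemma}

\begin{proof}
A vertex mixed on $K_t$ is mixed on one of its edges, and so lies in $K_{t+1}$. This gives the last assertion. Let $K^0\subsetneq K^1\subsetneq\cdots$ be the distinct sets among the $K_t$. No vertex outside $K^{j+1}$ is mixed on $K^j$.

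Suppose that $K^{i+\ell}$ exists and has no vertex complete to $K^i$. Then $K^{i+\ell}\setminus K^{j+1}$ is anticomplete to $K^j$ for $i\leq j<i+\ell$. So some vertex of $K^{i+\ell}$ has distance at least $\ell$ from $K^i$ within $K^{i+\ell}$, which is impossible. Hence $K^{i+\ell}$ has larger clique number than $K^i$. There are therefore at most $4\ell$ distinct sets, and two consecutive members of $K_0,K_\Delta,\ldots,K_{4\ell\Delta}$ coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{p6}]
Let $(G,L_0)$ be the instance. We may assume that $G$ is connected and has an edge $y_0z_0$. For an assignment $L$ of nonempty lists, define symmetric relations $\perp_0\ \subseteq\ \perp_1\ \subseteq\cdots$ on $V(G)$. Let $u\perp_0v$ if $L(u)\cap L(v)\neq\emptyset$. Obtain $\perp_{t+1}$ from $\perp_t$ by adding the pairs given by the following rule.
\begin{itemize}
\item[(P)] If $w-u-v$ is an induced path whose vertices are pairwise related by $\perp_t$, and $q\perp_tu$ and $q\perp_tv$, then $q\perp_{t+1}w$.
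\end{itemize}
Call $L$ \emph{clean} if $y_0\not\perp_{17\ell}z_0$ and no induced $P_6$ has its vertices pairwise related by $\perp_{17\ell}$.

\sta{\label{clean}One can compute in polynomial time a set of clean reduced assignments contained in $L_0$ such that every $L_0$-coloring respects one of them.}

Put $s=30\cdot5^{17\ell}$. Call a tuple $F$ bad if, with the relations computed in $G|F$, either it contains an induced $P_6$ whose vertices are pairwise related by $\perp_{17\ell}$, or it begins with $y_0,z_0$ and $y_0\perp_{17\ell}z_0$. A derivation of $u\perp_tv$ involves at most $2\cdot5^t$ vertices, so an assignment without bad tuples is clean. Enlarging the lists enlarges the relations. It remains to check the third hypothesis of Theorem \ref{profile}, with $m=r+3$.

In a homogeneous sequence, the relations $\perp_t$ are the same in every term. We show by induction on $t$ that positions related by $\perp_t$ are unlinked. This is clear for $t=0$. Let $q,w,u,v$ be as in (P), and suppose that $q$ is linked to $w$. Reversing the sequence if necessary, $q^1$ is adjacent to $w^j$ for all $j>1$. By induction, $v^2-u^2-w^2-q^1-w^3-u^3$ and the edges $u^jv^j$ with $j\geq4$ form an induced $P_6+rP_2$, a contradiction.

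Now a bad term of the first kind gives an induced $(r+3)P_6$. If all terms are of the second kind, then the first two positions are linked. Both are impossible, so \eqref{clean} holds.

\medskip
Fix a clean reduced $L$ contained in $L_0$. It suffices to give a polynomial-time test that accepts if $G$ has an $L$-coloring, and accepts only if $G$ has an $L_0$-coloring.

Let $G'$ be the graph induced on the vertices with at least two colors in their lists. Let $Z_t$ be the set of vertices of $G'$ related by $\perp_t$ to all vertices of $G'$. Big vertices lie in $Z_0$. If $q,w\in V(G')$ have disjoint lists, then $L(q)$ meets every list in $G'$ other than $L(w)$. So (P) yields the following.

\sta{\label{spread}Let $w-u-v$ be an induced path of $G'$ whose vertices are pairwise related by $\perp_t$. If each of $u,v$ lies in $Z_t$ or has a list different from $L(w)$, then $w\in Z_{t+1}$.}

A \emph{piece} is an inclusion-maximal set among those that are a component of both $Z_t$ and $Z_{t+2}$ for some $t$ with $\ell\leq t\leq9\ell$. By \eqref{spread} and Lemma \ref{plateau}, pieces are modules of $G'$ and they cover $Z_\ell$. If two sets of this form meet or are joined by an edge, then one contains the other. So pieces are pairwise anticomplete. They lie in $Z_{9\ell}$, and all other vertices of $G'$ have lists of size two.

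Two kinds of pieces can be handled directly. Note that if a set is the union of two nonempty sets complete to each other, then we can test it for an $L$-coloring: divide the four colors between the two sets in all ways, and use the fourth bullet of Theorem \ref{knownpoly}.

\sta{\label{isolated}If a piece $K$ is a component of $G'$, then one can decide in polynomial time whether $K$ has an $L$-coloring.}

We may assume that $|K|\geq2$ and that $K$ is anticonnected. By Gallai's theorem \cite{Gallai}, the maximal proper modules of $G|K$ partition $K$. Call a color $i$ \emph{global} if some edge of $K\cap L^{(i)}$ joins two of these modules.

Suppose that $i$ is global. Apply Lemma \ref{plateau} in $G|K$, with $\Delta=1$, to the sets of vertices related by $\perp_{9\ell+t}$ to all vertices of $G$ with list $\{i\}$. We obtain a module containing the edge above, and it must be $K$. Thus, if all four colors are global, each vertex of $K$ is related by $\perp_{13\ell}$ to all vertices of $G$. Now apply Lemma \ref{plateau} in $G$ to the sets of vertices related by $\perp_{13\ell+t}$ to all vertices of $G$. We obtain a module of $G$ that contains $K$ and, as $L$ is clean, does not contain $y_0$. Since $G$ is connected, some vertex is complete to this module. That vertex has a one-element list, so its color is in no list on $K$, a contradiction.

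So some color, say $4$, is not global. Each maximal proper module $M$ has a vertex complete to it, and hence receives at most three colors. Call $A\subseteq[3]$ \emph{sufficient} for $M$ if $M$ has an $L$-coloring with at most three colors, all from $A\cup\{4\}$. Theorem \ref{knownpoly} lets us test this. Now $K$ has an $L$-coloring exactly when we can choose a sufficient set for each $M$ so that adjacent modules receive disjoint sets.

Replace each $M$ by a stable set with one vertex of list $[3]\setminus A$ for each insufficient $A$, keeping the adjacency between modules. This stable set can be colored from a set $A'\subseteq[3]$ exactly when $A'$ is sufficient. The graph $G|K$ is $P_6$-free because $L$ is clean. So is the new graph, since no two vertices of $P_6$ have the same neighbors. One more use of Theorem \ref{knownpoly} gives \eqref{isolated}.

\medskip
Say that two vertices with lists of size two \emph{cross} if their lists share exactly one color.

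\sta{\label{crossing}Let $K$ be a piece whose neighborhood $M$ in $G'$ contains two crossing vertices. Let $C\supseteq K$ be the set of vertices of $G'$ complete to $M$. Then every edge of $G'$ leaving $M\cup C$ has an end in $M$, and its ends have disjoint lists.}

Let $K$ be a component of $Z_t$ and $Z_{t+2}$, so that $M\cap Z_{t+2}=\emptyset$, and let $c\in K$. Each deduction below is an application of \eqref{spread} to the indicated path. Crossing vertices $p,p'\in M$ are adjacent, by $p-c-p'$. Suppose that $d\in V(G')\setminus(K\cup M)$ is adjacent to $p\in M$, and is big or crosses $p$. Then $d\in Z_{t+1}$, by $d-p-c$. Every vertex with a list of size two crosses some vertex of $M$, and so $C\subseteq Z_{t+1}$.

Let $d\in V(G')\setminus(M\cup C)$ be adjacent to $p\in M$, with $L(d)\cap L(p)\neq\emptyset$. If $L(d)=L(p)$, then $d$ is adjacent to any $p'\in M$ crossing $p$, by $p'-p-d$. So in all cases $d\in Z_{t+1}$. The crossing pairs form a connected graph on $M$, and $d$ is mixed on $M$. Hence there are crossing $p,p'\in M$ with $p'-p-d$ induced. This puts $p'$ in $Z_{t+2}$, a contradiction.

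Finally, let $e\in V(G')\setminus(M\cup C)$ be adjacent to $d\in C$. Choose $p\in M$ whose list meets $L(e)$ and differs from it. By the previous paragraph, $p-d-e$ is induced, and this puts $p$ in $Z_{t+2}$. So \eqref{crossing} holds.

\medskip
The sets $K$ of \eqref{isolated} and $M\cup C$ of \eqref{crossing} can be colored independently of the rest of $G$. We test each for an $L$-coloring, reject if one fails, and otherwise delete them all from $G'$ to obtain $G''$. By \eqref{crossing}, each piece is deleted entirely or not at all. For each remaining piece there is a set $T$ such that all its neighbors in $G'$ have list $T$ or $\overline T$. Call a piece \emph{big} if it contains a big vertex. A remaining big piece has a neighbor in $G'$, and none of its neighbors was deleted from $G'$.

For each two-element set $T$, let $X_T$ be the set of vertices of $G''$ that have list $T$ and lie in no piece. For a remaining piece $K$, put $N_T(K)=N(K)\cap X_T$ and $L(K)=\bigcup_{v\in K}L(v)$. Let $\Gamma_T$ be the graph induced on $X_T$ together with one \emph{representative} from each piece $K$ for which $N_T(K)$ and $L(K)\cap T$ are nonempty. We choose the representative so that its list meets $T$, and so that it is big if possible. As $L$ is clean, $\Gamma_T$ is $P_6$-free. A vertex of $X_T$ is \emph{active} if its component in $\Gamma_T$ contains a big vertex, and $(K,T)$ is \emph{active} if this holds for the representative of $K$.

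\sta{\label{active}If $x\in X_T$ is active and $d$ is a neighbor of $x$ in $G''$ whose list meets $T$, then $d$ lies in $X_T$ or in a piece.}

Suppose not; then $d$ crosses $x$. Take a shortest path $v_0-\cdots-v_h=d$ from a big vertex to $d$ in $G|(V(\Gamma_T)\cup\{d\})$. The vertex $d$ is not adjacent to $v_0$, so $v_1\in X_T$. All lists on the path meet $T$. By \eqref{spread} and induction, each $v_j$ has list $T$ or lies in $Z_j$. Hence $d\in Z_\ell$, so $d$ lies in a piece. So \eqref{active} holds.

\medskip
We now build a $2$-CNF formula $\Phi$. Each vertex of $G''$ that is neither active nor in a big piece has a variable choosing between its two colors. For each active $(K,T)$ and each nonempty $S\subseteq T\cap L(K)$ there is a variable $x_{K,S}$, called a \emph{demand}. Its intended meaning is that some color of $S$ is absent from $N_T(K)$.

Write $T=\{a,a'\}$. The demand $x_{K,\{a\}}$ is \emph{rigid} if some vertex of $K$ has a neighbor in $G$ with list $\{a'\}$. A coloring of the active vertices \emph{meets} this rigid demand if all of $N_T(K)$ has color $a'$. It meets any other demand of $(K,T)$ if $N_T(K)$ is monochromatic. The clauses of $\Phi$ express the following.
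\begin{itemize}
\item[(F1)] Adjacent vertices that have variables receive different colors.
\item[(F2)] For active $(K,\{a,a'\})$, the demands $x_{K,\{a\}}$ and $x_{K,\{a'\}}$ are not both true.
\item[(F3)] If $(K,T)$ is active, $K$ is not big, and $v\in K$ receives $a\in T$, then $x_{K,\{a\}}$ is true.
\item[(F4)] Let $K$ be big, with all its neighbors in $G'$ lying in $X_T\cup X_{\overline T}$. Let $A\subsetneq[4]$ be such that $K$ has no $L$-coloring with colors from $A$, and put $S=L(K)\setminus A$. Then $x_{K,S\cap T}\vee x_{K,S\cap\overline T}$ holds. Here $x_{K,\emptyset}$ means false, and $x_{K,S'}$ means true if $\emptyset\neq S'\subseteq T'\in\{T,\overline T\}$ and $N_{T'}(K)=\emptyset$.
\item[(F5)] Every set of at most two true demands is met by some $L$-coloring of the active vertices.
\end{itemize}
These clauses can be computed using Theorem \ref{knownpoly}. Our test accepts if $\Phi$ is satisfiable. An $L$-coloring of $G$ satisfies $\Phi$ when the demands are given their intended meaning. For the converse, fix a satisfying assignment.

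\sta{\label{meet}Some $L$-coloring of the active vertices meets all true demands.}

By \eqref{active}, the sets $X_T$ can be treated separately; say $T=\{1,2\}$. Consider the subgraph of $\Gamma_T$ induced on the active vertices of $X_T$ and the representatives of those $K$ for which $(K,T)$ has a true demand. Precolor the representative of $K$ with $a$ if $x_{K,\{a\}}$ is true and rigid. It suffices to extend this precoloring to a proper $2$-coloring.

If that is impossible, there is an induced odd cycle, or an induced path of the wrong parity between two precolored vertices. Either has at most five vertices, and by (F5) it contains at least three representatives. Representatives are pairwise nonadjacent. So it is a path $v_1-x-v_2-x'-v_3$, where $v_i$ represents a piece $K_i$, the vertex $v_1$ is precolored $1$, and $v_3$ is precolored $2$. By (F5) again, $v_2$ is not precolored.

By rigidity, some $w\in K_1$ has a neighbor $q$ with list $\{2\}$. Since $x_{K_3,\{2\}}$ exists, there is $w'\in K_3\cap L^{(2)}$. As $L$ is reduced, $q$ has no neighbor in $L^{(2)}$. Moreover, some $v\in K_2$ is nonadjacent to $q$. This is clear if $2\in L(K_2)$; otherwise the true demand of $(K_2,T)$ is $x_{K_2,\{1\}}$, and it is not rigid. Since pieces are modules of $G'$,
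\[q-w-x-v-x'-w'\]
is an induced $P_6$. Its last five vertices are pairwise related by $\perp_{9\ell}$, and $q$ is related by $\perp_0$ to $x,x',w'$. Applying (P) to $v-x'-w'$ and then to $w-x-v$ gives $q\perp_{9\ell+1}v$ and $q\perp_{9\ell+2}w$. This is impossible since $L$ is clean. So \eqref{meet} holds.

\medskip
Color the active vertices as in \eqref{meet}, and the vertices with variables as the assignment dictates. For active $(K,T)$, \emph{grant} to $K$ the color $a\in T$ with $x_{K,\{a\}}$ true, if there is one. If there is none but $x_{K,T}$ is true, grant the color of $T$ missing from $N_T(K)$. For a big piece $K$ as in (F4), also grant both colors of $T'\in\{T,\overline T\}$ if $N_{T'}(K)=\emptyset$.

A big piece is granted a set $A$ of at most three colors, and whenever $x_{K,S'}$ is true, $S'$ meets $A$. By (F4), the piece has an $L$-coloring with colors from $A$, and we use it. Together with (F3), this shows that for every active $(K,T)$, the piece $K$ uses no color of $T$ except the granted one. Color the deleted sets and the vertices outside $G'$ from their lists.

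By \eqref{active}, a conflict can now arise only if, for some active $(K,T)$ with $T=\{a,a'\}$, the granted color $a$ appears on $N_T(K)$. Then $x_{K,\{a\}}$ is true and not rigid, and all of $N_T(K)$ has color $a$. Change color $a$ to $a'$ throughout $K$. No neighbor of $K$ has list $\{a'\}$, and by \eqref{crossing} no deleted neighbor of $K$ has list $T$. So this removes the conflict and creates none. Only vertices with $L_0(v)=[4]$ are recolored, and we end with an $L_0$-coloring of $G$.
\end{proof}

\section{Four-vertex paths and majority}\label{sec:p4}

Call $(G,L)$ \emph{tame} if every induced $P_4$ contains two vertices with disjoint lists. Shrinking the lists preserves tameness. Let $B$ be a union of components of the set of big vertices. A \emph{ban} is a pair $(d,a)$ with $d\in B$ and $a\in L(d)$. A coloring of $G-B$ \emph{respects} this ban if no neighbor of $d$ has color $a$. Majority operations are a standard way of showing that constraints can be checked two at a time \cite{JCC}, and the following lemma plays that role for bans.

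\begin{lemma}\label{majority}
Let $(G,L)$ be tame, let $B$ be as above, and let $\phi_1,\phi_2,\phi_3$ be $L$-colorings of $G-B$. Then some $L$-coloring of $G-B$ respects every ban that is respected by at least two of $\phi_1,\phi_2,\phi_3$.
\end{lemma}

\begin{proof}
For $v\notin B$, replace $L(v)$ by $\{\phi_1(v),\phi_2(v),\phi_3(v)\}$. A vertex whose list now has one color can keep that color without harm, so we delete it. Add all edges between vertices with disjoint lists. The three colorings remain proper, and tameness takes this form:
\begin{itemize}
\item[(T)] A four-vertex path in which consecutive lists intersect has a chord.
\end{itemize}
For $v\notin B$ with $|L(v)|=2$, let $\mu(v)$ be the color that $v$ receives in two of the three colorings. The partial coloring $\mu$ is proper.

Group the components of the set of big vertices of $G-B$ by their neighborhoods, and call the union of each group a \emph{block}. All neighbors of a block have lists of size two. A vertex is \emph{shared} if it is a neighbor of at least two blocks.

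\sta{\label{port}Let $K$ be a block, and let $p\in N[K]$ have a neighbor $d\notin N[K]$ with $L(p)\cap L(d)\neq\emptyset$. Then $p$ is complete to $K$, and $d$ is adjacent to every vertex of $N[K]$ that is nonadjacent to $p$.}

The vertex $p$ lies in $N(K)$, so it has a neighbor in every component of $K$. For the first assertion, apply (T) to paths $d-p-c-c'$ with $c,c'\in K$. For the second, apply (T) to paths $d-p-c-z$ with $c\in K$ and $z\in N(K)$. So \eqref{port} holds.

\sta{\label{common}Let $K,K'$ be distinct blocks and $C=N(K)\cap N(K')$. Then $C$ is complete to $N[K]\setminus C$ and to $N[K']\setminus C$, and each $\phi_j$ uses at most two colors on $C$. Moreover, every nonempty set of shared vertices of $N(K)$ with pairwise intersecting lists lies in one such set $C$.}

Completeness follows from \eqref{port}, with $d$ in the other block. If $\phi_j$ used three colors on $C$, then $N[K]\setminus C$ and $N[K']\setminus C$ would be stable. This forces $N(K)=C=N(K')$, contrary to the definition of a block.

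Now let $p,p'\in N(K)$ have intersecting lists. Suppose that $p$ alone is adjacent to a vertex $c'$ of one block, and $p'$ alone to a vertex $c''$ of another, both different from $K$. Then $p,p'$ are adjacent by the first assertion, and $c'-p-p'-c''$ violates (T). So the sets of blocks adjacent to $p$ and to $p'$ are nested, and \eqref{common} holds.

\medskip
By \eqref{common}, the shared vertices of $N(K)$ form a union of anticomponents of $N[K]$. We call these anticomponents \emph{parts}. A part that meets $N(K')$ is also an anticomponent of $N[K']$. The unshared vertices of $N[K]$ form the \emph{core} of $K$, which is complete to each part in $N(K)$. The cores, the parts and the remaining single vertices partition $G-B$ into \emph{regions}.

For a region $R$, put $R^+=N[K]$ if $R$ is the core of $K$, and $R^+=R$ otherwise. For $d\in V(G)\setminus R^+$ and $a\in L(d)$, put
\[J_R(d,a)=\{j\in[3]:\ d\text{ has a neighbor }p\in R^+\text{ with }\phi_j(p)=a\}.\]
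An $L$-coloring $\psi$ of $R$ is \emph{safe} if $|J_R(d,\psi(p))|\geq2$ whenever $p\in R$ is adjacent to $d\notin R^+$ and $\psi(p)\in L(d)$.

\sta{\label{chain}For fixed $R$ and $a$, the sets $J_R(d,a)$ are nested.}

Otherwise $L^{(a)}$ contains vertices $d_1,d_2\notin R^+$ and $p_1,p_2\in R^+$, with $d_i$ adjacent to $p_j$ exactly when $i=j$. Then $R^+\subseteq N[K]$ for some block $K$. Neither $d_i$ is complete to $R^+$, so both lie outside $N[K]$. By \eqref{port}, $p_1p_2$ is an edge, and then by (T) so is $d_1d_2$. For $c\in K$, the path $c-p_1-d_1-d_2$ violates (T). So \eqref{chain} holds.

\medskip
On a region that is not a core, $\mu$ is safe. Define $\psi$ on each such region to be a safe coloring with as few colors as possible.

\sta{\label{twins}If $A$ is a part and $\phi_k(A)=\{a\}$, $\phi_l(A)=\{a'\}$ with $a\neq a'$, then $|\psi(A)|=1$.}

Here $A$ is stable and all its lists are $\{a,a'\}$. By \eqref{port}, no vertex whose list meets $\{a,a'\}$ is mixed on $A$. The third coloring uses $a$ or $a'$ on $A$, say $a$. Then $\phi_k$ is safe on $A$, and \eqref{twins} holds.

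\sta{\label{core}Let $R$ be the core of $K$, and put $S=N[K]\setminus R$. Then $R$ has a safe coloring that uses no color of $\psi(S)$.}

We may assume that no $\phi_j$ restricts to such a coloring. So each $j\in[3]$ can be given one of the following two types.

\emph{Type I: there are a part $A_j\subseteq S$ and a color $a_j\in\phi_j(R)\cap\psi(A_j)$.} Since $R$ is complete to $S$, we have $a_j\notin\phi_j(S)$. Since $\psi$ is safe on $A_j$, for both $k\neq j$ we have $a_j\in\phi_k(A_j)$, and hence $a_j\notin\phi_k(R)$.

\emph{Type II: there are adjacent $p_j\in R$ and $d_j\notin N[K]$ with $a_j=\phi_j(p_j)\in L(d_j)$ and $J_R(d_j,a_j)=\{j\}$.} In this case:
\begin{itemize}
\item[($*$)] If $z\in N[K]$ and $\phi_k(z)=a_j$ for some $k\neq j$, then $\phi_j(z)\neq a_j$ and $z\notin S$.
\end{itemize}
Indeed, $z$ is nonadjacent to $d_j$, so it is adjacent to $p_j$ by \eqref{port}. Suppose that $z$ has a neighbor $c'$ in another block. The only possible chord of $d_j-p_j-z-c'$ is $d_jc'$. But then \eqref{common} makes $d_j$ adjacent to $z$, a contradiction. In particular, none of the three colorings uses $a_j$ on $S$.

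The colors $a_1,a_2,a_3$ are distinct. For two indices of type II this follows from \eqref{chain}. If $j$ has type I and $k\neq j$, then $\phi_k(R)$ contains $a_k$ and not $a_j$. Let $b$ be the fourth color. We record two facts.

First, let $j$ have type II, and let $k,l$ be the other indices. Since $|L(p_j)|=2$, the colorings $\phi_k,\phi_l$ give $p_j$ the same color, different from $a_j$. It is not $a_k$: use $a_k\notin\phi_l(R)$ if $k$ has type I, and ($*$) if $k$ has type II. Likewise it is not $a_l$. So it is $b$, and neither $\phi_k$ nor $\phi_l$ uses $b$ on $K\cup S$.

Second, let $k$ have type I. Distinct parts in $S$ are complete to each other, so
\[\phi_k(A_k)\subseteq\{b\}\cup\{a_l:\ l\neq k,\ l\text{ has type I, and }A_l=A_k\}.\]

Suppose that all indices have type II. Then $S=\emptyset$, and $\phi_1(K)\subseteq\{a_2,a_3\}$. Color $K$ by $\phi_1$ and $N(K)$ by $\mu$. A conflict would give $z\in N(K)$ with $\phi_2(z)=\phi_3(z)\in\{a_2,a_3\}$, contrary to ($*$). So this coloring is proper, and it is safe because $K$ has no neighbors outside $N[K]$. It remains to exclude the other cases.

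Suppose that $j$ has type II and $k$ has type I, and let $l$ be the third index. The two facts show that $l$ has type I, that $A_l=A_k$, and that $\phi_k(A_k)=\{a_l\}$ and $\phi_l(A_k)=\{a_k\}$. As $a_k,a_l\in\psi(A_k)$, this contradicts \eqref{twins}.

So all indices have type I. Suppose that $A_1,A_2,A_3$ are not all equal; say $A_3$ differs from the other two. Then $\phi_3(A_3)=\{b\}$. Each of $A_1,A_2$ also meets $L^{(b)}$, by the second fact and, when $A_1=A_2$, by \eqref{twins}. By \eqref{common}, the three parts lie in a set on which $\phi_3$ uses at most two colors. But $\phi_3$ uses $a_1,a_2,b$ there.

Finally, suppose that $A_1=A_2=A_3=A$. By \eqref{common}, $\phi_j(A)=\{a_1,a_2,a_3\}\setminus\{a_j\}$ for each $j$. Since $|\psi(A)|\geq3$, no $\phi_j$ is safe on $A$. So there are vertices $d_j$ and colors $e_j$ with $J_A(d_j,e_j)=\{j\}$, and \eqref{chain} gives $\{e_1,e_2,e_3\}=\{a_1,a_2,a_3\}$. Two of the colorings use $e_j$ on $A$, so $d_j$ is mixed on $A\cap L^{(e_j)}$. Thus $d_j\notin N[K]$, and \eqref{port} shows that $A\cap L^{(e_j)}$ is connected. Any two vertices of $A$ lie together in one of these three sets. Hence $A$ is connected as well as anticonnected, and so it contains an induced $P_4$ \cite{Seinsche}. This contradicts (T). So \eqref{core} holds.

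\medskip
Extend $\psi$ to the cores by \eqref{core}. By safety, a ban violated by $\psi$ is violated by at least two of the $\phi_j$. It remains to check that $\psi$ is proper.

Suppose that adjacent vertices $p\in R$ and $d\in R'$ in distinct regions both have color $a$. If $R,R'$ are the cores of $K,K'$, then $c-p-d-c'$ violates (T) for $c\in K$ and $c'\in K'$. So we may assume that $R'$ is not a core. By \eqref{core}, it is disjoint from $R^+$. Since $\psi$ is safe on $R'$, we may assume that $p$ has neighbors $d_1,d_2\in R'$ with $\phi_1(d_1)=\phi_2(d_2)=a$. Since $\psi$ is safe on $R$, we get $J_R(d_1,a)=\{2,3\}$ and $J_R(d_2,a)=\{1,3\}$, contrary to \eqref{chain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{p4}]
Call a tuple bad if it induces a $P_4$ with pairwise intersecting lists. A homogeneous sequence of $r$ bad tuples induces $rP_4$. By Theorem \ref{profile}, we may assume that $(G,L)$ is tame.

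Let $W$ be the set of big vertices; it induces a $P_4$-free graph. Let $B$ be a union of components of $W$. A set of bans is \emph{feasible} if some $L$-coloring of $G-B$ respects all of them. The \emph{table} of $(L,B)$ records the feasible sets of size at most two. By Lemma \ref{majority}, a set of at least three bans is feasible whenever all its proper subsets are. Hence a set of bans is feasible exactly when all its subsets of size at most two are in the table. The table of $(L,W)$ can be computed by \textsc{2SAT}, and the table of $(L,\emptyset)$ answers the problem.

We prove the following by induction on $h\leq4$, for all tame instances. If $B'\subseteq B$ are unions of components of $W$, and $B\setminus B'$ has clique number at most $h$, then the table of $(L,B')$ can be computed from that of $(L,B)$ in polynomial time. The case $h=0$ is trivial. Removing one component at a time, we may assume that $K=B\setminus B'$ is connected.

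If $|K|=1$, branch on the color of its vertex. Otherwise $K$ is the union of two nonempty sets complete to each other \cite{Seinsche}, and we branch on the $16$ ways of dividing the colors between them. In each branch we obtain an assignment $L'$ under which the set $K'$ of big vertices of $K$ has clique number less than $h$. The table of $(L,B')$ is the union of the tables of $(L',B')$ over all branches. By induction, it is enough to compute the table of $(L',B'\cup K')$.

Given at most two bans, we therefore seek an $L'$-coloring $\theta$ of $K\setminus K'$ that respects them, such that they form a feasible set for $(L,B)$ together with the bans $(v,\theta(v))$ for $v\in K\setminus K'$. The lists on $K\setminus K'$ have size at most two, and feasibility is a condition on at most two bans at a time. So this is an instance of \textsc{2SAT}.
\end{proof}

\section{Proof of Theorem \ref{hard}}\label{sec:hard}

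We reduce from \textsc{3SAT}. Joining vertices with disjoint lists in order to destroy induced paths is a familiar device; see \cite{CGKP,GPS,HLS}. We abbreviate a list such as $\{1,2\}$ to $12$.

\begin{proof}[Proof of Theorem \ref{hard}]
Membership in \textsf{NP} is clear. Given a formula with three literals per clause, we build graphs $G_1$ and $G_2$. For each variable, take two adjacent \emph{literal vertices} $x,\bar x$ with list $12$; color $1$ stands for false. A \emph{wire} from a literal vertex is a new path whose first vertex is adjacent to that literal vertex. The lists along a \emph{forward} wire form an initial segment of $13,34,24,12,13$. Those along a \emph{backward} wire form an initial segment of $24,34,13,12$. For each clause $l_1\vee l_2\vee l_3$, add a \emph{clause vertex} with list $123$, adjacent to the last vertices of three new wires:
\begin{itemize}
\item in $G_1$, a forward wire with four vertices from $l_1$, and backward wires with four and two vertices from $\bar l_2$ and $\bar l_3$, respectively;
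\item in $G_2$, forward wires with three, four and five vertices from $l_1,l_2,l_3$, respectively.
\end{itemize}
Let $C$ be the stable set of clause vertices. The other vertices fall into four \emph{classes} $V_{12},V_{34},V_{13},V_{24}$ according to their lists. Make $V_{12}$ complete to $V_{34}$, and $V_{13}$ complete to $V_{24}$. Finally, add a clique $Q=\{q_1,q_2,q_3,q_4\}$, and join $q_i$ to each vertex whose list omits $i$. The resulting graph is $4$-colorable exactly when the vertices outside $Q$ can be colored from their lists.

\sta{\label{sat}Each of $G_1,G_2$ is $4$-colorable if and only if the formula is satisfiable.}

If $l_i$ is false, its wire is forced to take the colors $3,4,2,1,3$ if it is forward, or $4,3,1,2$ if it is backward, truncated to its length. This \emph{default} coloring is available whatever the value of $l_i$. If $l_i$ is true, every vertex of the wire may instead take the other color of its list. The default colors of the three last vertices are $1,2,3$ in some order. Hence the clause vertex can be colored exactly when one of its literals is true. So \eqref{sat} holds.

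\sta{\label{pair}Every induced $P_5$ disjoint from $Q$ contains two vertices with complementary lists.}

A path with no such pair uses none of the edges added between classes. If it contains a literal vertex, then it avoids the second vertex of every wire, which has list $34$. It then lies in a double star and has at most four vertices.

Otherwise it lies within one clause vertex and its three wires. Vertices at distance two on a wire have complementary lists. So a five-vertex path must consist of the clause vertex and the last two vertices of two wires. The last two lists of the three wires are $(24,12),(13,12),(24,34)$ in $G_1$, and $(34,24),(24,12),(12,13)$ in $G_2$. In each graph, any two of these pairs together contain complementary lists. So \eqref{pair} holds.

\medskip
Call a set \emph{thin} if it is $V_{24}\cup V_{34}$ or the union of $C$ and one class. By construction, the components of a thin set have at most three vertices in $G_1$, and at most two in $G_2$.

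\sta{\label{thin}If a path $P$ with at least two vertices meets $Q$, then the vertices anticomplete to $P$ lie in a thin set.}

The non-neighbors of $q_4$ form $V_{24}\cup V_{34}$. For $i\leq3$, the non-neighbors of $q_i$ are $C$ and the two classes whose lists contain $i$. Every neighbor of $q_i$ is complete to one of these two classes. So \eqref{thin} holds.

\medskip
Put $A=V_{12}\cup V_{34}$ and $B=V_{13}\cup V_{24}$. Let $P,P'$ be anticomplete induced paths in $G_1$ or $G_2$, where $P$ has at least five vertices, and $P'$ has four vertices in the case of $G_1$ and three in the case of $G_2$. Then $P'$ lies in no thin set. By \eqref{thin} and \eqref{pair}, the path $P$ avoids $Q$ and meets both classes of $A$ or both classes of $B$. So $P'$ avoids $Q$ and these two classes. As $P'$ lies in no thin set, it meets both remaining classes, which $P$ must then avoid. Thus one of the paths lies in $A\cup C$ and meets both classes of $A$, while the other lies in $B\cup C$ and meets both classes of $B$.

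In $G_1$, the set $B\cup C$ induces a complete bipartite graph together with isolated vertices, and this has no induced $P_4$. Hence $G_1$ is $(P_5+P_4)$-free.

In $G_2$, every vertex anticomplete to both paths lies in the stable set $C$. Hence $G_2$ is $(P_5+P_3+P_2)$-free. Moreover, the vertices of $P$ outside $C$ form two nonempty sets complete to each other, so they form a subpath with at most three vertices. Since $C$ is stable, $P$ has at most five vertices. Hence $G_2$ is also $(P_6+P_3)$-free, and the theorem follows from \eqref{sat}.
\end{proof}

\end{document}
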